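\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\AB}{\mathcal A^\beta}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{A necessary and sufficient condition for convergence\\ to the Airy$_\beta$ line ensemble}
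\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the largest particles of a $\beta$-corners process with an arbitrary top row, rescaled around their deterministic edge, converge to the Airy$_\beta$ line ensemble. For each $\beta>0$ this happens if and only if one explicit Lyapunov-type ratio tends to infinity. We assume no limiting density, no rate of divergence, and no relation between the size of the top row and the observed level. The same criterion holds for the Dyson Brownian Motion with arbitrary initial data, and a version of it is sufficient at interior edges.

The proofs rest on a time inversion, under which four Taylor coefficients of the Stieltjes transform are almost conserved.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The largest eigenvalues of Gaussian $\beta$ ensembles converge to the Airy$_\beta$ point process, whose top point has the Tracy--Widom$_\beta$ law \cite{RRV}. The dynamical version of this limit is the Airy$_\beta$ line ensemble $\AB_1(t)\ge\AB_2(t)\ge\cdots$, a stationary family of continuous curves. It was obtained for $\beta\ge1$ in \cite{La}, and for all $\beta>0$ in \cite{GXZ,HZ}. Gorin, Xu, and Zhang define it through the moments of its Laplace transform \cite[Theorem 1.4]{GXZ}. They prove that it is the edge limit of the Gaussian $\beta$-corners process and of the Dyson Brownian Motion (DBM) started from zero \cite[Theorems 1.5 and 1.6]{GXZ}, and they predict that it is universal. Huang, Xu, and Xu \cite{HXX} recently confirmed this for a large family of systems, observed at a macroscopic time at which the limiting density has a square-root edge.

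For sums of independent random variables, the Lindeberg--Feller theorem says exactly which arrays have a Gaussian limit under the natural normalization. This paper gives a counterpart for the two models of \cite{GXZ}, started from completely arbitrary data. There are two types of results:
\begin{itemize}
\item A necessary and sufficient condition for the largest particles to converge to the Airy$_\beta$ line ensemble (Theorems \ref{thm:cor} and \ref{thm:dbm}), and a sufficient condition at every other edge (Theorem \ref{thm:all}).
\item A characterization of the Airy$_\beta$ line ensemble, among solutions of its stochastic evolution equation, by the limits of four real numbers as $t\to-\infty$ (Theorem \ref{thm:char}).
\end{itemize}

\subsection{Corners processes and DBM with arbitrary initial data}

Fix $\beta>0$ and take real numbers $\lambda_1\ge\dots\ge\lambda_N$.

\begin{definition}\label{def:cor}
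The $\beta$-corners process with top row $\lambda$ is the array $\{y_i^n\}_{1\le i\le n\le N}$ with $y^N=\lambda$, in which $y_1^{n-1}\ge\dots\ge y_{n-1}^{n-1}$ are the roots of $\sum_{i=1}^n\omega_i\prod_{j\ne i}(z-y_j^n)$. The weights $\omega_i$ are independent Gamma variables of shape $\beta/2$ and mean $1$, sampled anew at each level.
\end{definition}

For distinct $\lambda_i$ this is equivalent to the density in \cite[Definition 1.2]{GXZ}, see \cite{An,FR}. The roots are continuous in $\lambda$, so the definitions also agree when there are ties. For $\beta=1,2,4$ the array consists of the eigenvalues of the corners of a uniformly random self-adjoint matrix with spectrum $\lambda$.

\begin{definition}
The DBM started from $\lambda$ is the ordered solution (see \cite{CL}) of
\[
\dd\lambda_i(\tau)=\sqrt{2/\beta}\,\dd B_i(\tau)+\sum_{j\ne i}\frac{\dd\tau}{\lambda_i(\tau)-\lambda_j(\tau)},\qquad \lambda_i(0)=\lambda_i .
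\]
\end{definition}
Our time $\tau$ corresponds to the time $2\tau/\beta$ in \cite{GXZ}.

We parameterize the edges by a real number $\xi$ different from all $\lambda_i$. Let $m$ be the number of $\lambda_i$ larger than $\xi$, and put $a_i=(\xi-\lambda_i)^{-1}$ and $p_j=\sum_i a_i^j$. For the corners process we assume $p_1\ne0$ and set $b=p_2/p_1$. For the DBM we set $b=0$. In both cases
\begin{equation}\label{eq:par}
\sigma^3=\sum_i a_i(a_i-b)^2,\qquad \kappa=\sum_i a_i^2(a_i-b)^2,\qquad \ell=\frac{\sigma}{p_2}.
\end{equation}
We always assume $\sigma>0$. Reflecting the real line changes the sign of $\sigma$.

For the corners process let $K=p_1^2/p_2$, $E=\xi-1/b$, and $g=\sigma/b$. Then $\xi$ is a critical point of
\begin{equation}\label{eq:crit}
w\mapsto w-K\Big(\sum_i(w-\lambda_i)^{-1}\Big)^{-1},
\end{equation}
and the critical value $E$ is the edge that free probability predicts for level $N-K$. Put $j(k)=m$ if $p_1>0$, and $j(k)=m-k$ if $p_1<0$. The rescaled particles are
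\begin{equation}\label{eq:Xcor}
X_i(t)=\frac{y^{N-k}_{j(k)+i}-E}{\ell}+\frac{k-K}{g}+\frac{t^2}{4},\qquad k=k(t)=\lfloor K+tg^2\rfloor .
\end{equation}
For the DBM let $\tau=1/p_2$ and $E=\xi+\tau p_1$, and define
\begin{equation}\label{eq:Xdbm}
X_i(t)=\frac{\lambda_{m+i}(\tau+t\ell^2)-E}{\ell}-t\ell p_1+\frac{t^2}{4}.
\end{equation}
If the particle in question does not exist, we set $X_i(t)=-\infty$ for $i\ge1$ and $X_0(t)=+\infty$.

The largest particles correspond to $\xi>\lambda_1$. As $\xi$ runs over $(\lambda_1,\infty)$, the time $\tau$ increases from $0$ to $\infty$, and $K$ increases from the multiplicity $\mu$ of $\lambda_1$ to $N$. Thus every time $\tau>0$, and every level $0<n<N-\mu$, corresponds to exactly one such $\xi$. The quantity that governs the limit is
\begin{equation}\label{eq:Lambda}
\Lambda=\sigma^3(\xi-\lambda_1)^3=\frac{\sum_i a_i(a_i-b)^2}{\max_i a_i^3}.
\end{equation}

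\subsection{Edge limits via the Airy$_\beta$ line ensemble}

In the following theorems $N$, $\lambda$, and $\xi$ depend in an arbitrary way on an index, which we suppress and send to infinity.

\begin{theorem}\label{thm:cor}
Fix $\beta>0$. For any sequence of $\beta$-corners processes and points $\xi>\lambda_1$, the following are equivalent.
\begin{enumerate}[(i)]
\item $\Lambda\to\infty$.
\item The curves $X_i$, $i\ge1$, converge in distribution to $\AB_i$, uniformly on compact sets of $t$ and jointly in finitely many $i$.
\item For each fixed $t\in\R$, $X_1(t)$ converges in distribution to the Tracy--Widom$_\beta$ law.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:dbm}
Fix $\beta>0$. Take any sequence of initial conditions $\lambda$ and times $\tau>0$ for the DBM, and define $\xi>\lambda_1$ by $\sum_i(\xi-\lambda_i)^{-2}=1/\tau$. For the curves \eqref{eq:Xdbm}, each of (ii) and (iii) is equivalent to
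\[
\Lambda=\sum_{i=1}^N\left(\frac{\xi-\lambda_1}{\xi-\lambda_i}\right)^3\to\infty .
\]
\end{theorem}

\begin{theorem}\label{thm:all}
Fix $\beta>0$. For either model and any points $\xi$, suppose that
\begin{equation}\label{eq:eps}
\eps:=(\kappa+b^4)^{1/4}/\sigma\to0 .
\end{equation}
Then (ii) holds, and $X_0\to+\infty$ in probability, uniformly on compact sets of $t$.
\end{theorem}

If $\xi>\lambda_1$, then $0\le b\le a_1$ and $\kappa\le a_1\sigma^3$, so that $\eps^4\le\Lambda^{-1/3}+\Lambda^{-4/3}$. Hence Theorem \ref{thm:all} contains the implications (i)$\Rightarrow$(ii).

\begin{example}
For the DBM started from zero, $\Lambda=N$, and $\tau=N$ gives the scaling of \cite[Theorem 1.6]{GXZ}. For the Gaussian corners process of variance $1$, fix $n$ and condition on level $N\to\infty$. In probability, $N^{-1}\sum\lambda_i\to0$, $N^{-2}\sum\lambda_i^2\to\beta/2$, and $\max|\lambda_i|/N\to0$. Therefore \eqref{eq:crit} with $K=N-n$ and $w=Nx$ converges to $nx+\beta/(2x)$. This gives $E\to\sqrt{2\beta n}$, $\ell\to\sqrt{\beta/2}\,n^{-1/6}$, $g\to n^{1/3}$, and $\Lambda\to n$, which is the scaling of \cite[Theorem 1.5]{GXZ}.
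\end{example}

\begin{example}
Let the top row consist of $m_1$ ones and $m_0$ zeros, and consider a level $n<m_0$. With $r=1-1/\xi$,
\[
n=\frac{m_0m_1(1-r)^2}{m_1+m_0r^2},\qquad \Lambda=\frac{m_0m_1r(1-r)^2}{m_1+m_0r}.
\]
Treating $r\le1/2$ and $r\ge1/2$ separately, one finds $\Lambda\asymp\min(m_1,n,m_0-n)$. So convergence holds exactly when these three numbers diverge, at whatever rates. Similarly, the DBM started from $\lambda_i=-i$ has $\Lambda\asymp\min(N,\tau)$ for $\tau\ge1$.
\end{example}

The closest earlier result is that of \cite{HXX}. It concerns the rightmost edge at a fixed macroscopic time, and it assumes that the empirical measures concentrate around a limiting family with square-root behavior. It also covers potentials, weighted corners, and discrete chains, which we do not consider. One-time Tracy--Widom limits for the DBM were proved in \cite{AdH,AgH} under assumptions on the initial density near the edge. For $\beta=2$, determinantal formulas give further sufficient conditions, see \cite{Jo,Ra}. To our knowledge, no necessary and sufficient condition was available for general $\beta$. The critical outliers of \cite{BBP} are a typical reason for $\Lambda$ to stay bounded.

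\begin{remark}
As in the Lindeberg--Feller theorem, our converse refers to the stated normalization. Its proof uses (iii) at large negative $t$. We do not prove that convergence at the single time $t=0$ forces $\Lambda\to\infty$, and we do not prove a converse at interior edges.
\end{remark}

\subsection{Methodology}

Like \cite{HXX}, we prove tightness of the Stieltjes transform and then apply the characterization of Huang and Zhang \cite{HZ}. The usual route to tightness is a rigidity estimate along complex characteristics \cite{HL,AdH,HXX}. Such estimates typically lose logarithmic or small polynomial factors in $N$. We cannot afford this, because $\Lambda$ may diverge arbitrarily slowly compared with $N$.

Instead we follow a single real characteristic, the line tangent to the edge at $t=0$. Watching a Stieltjes transform at a moving real point is reminiscent of the barrier method of \cite{BSS}. Our main observation is that the Brownian time inversion $(x,t)\mapsto(x/|t|,1/|t|)$ compresses the entire history before time $-T$ into an interval of length at most $1/T$. (A related change of variables appears for $\beta=2$ in \cite{AL}.) The first four Taylor coefficients of the inverted Stieltjes transform therefore barely move. The fourth one controls the distance to the nearest particle, so the estimate closes without any input on the other particles. Its initial value is $-\kappa/\sigma^4$, which explains both directions of the criterion. Complex characteristics are needed only after passing to the limit, where $N$ has disappeared.

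Section \ref{sec:char} proves the characterization. Section \ref{sec:cons} establishes the conservation law for the corners process. Section \ref{sec:conv} deduces the three theorems.

\medskip
\noindent\textbf{Notations.} The constants $c,C,T_*$, and those implicit in $O(\cdot)$, depend only on $\beta$ unless stated otherwise. We take $T_*$ large. The constant $C_p$ may also depend on $p\ge2$, which is arbitrary. We use the maximum norm on $\R^4$ and write $\be=(0,0,1,0)$.

\section{Characterization through time inversion}\label{sec:char}

\subsection{Pole evolutions}

Let $\cN$ be the set of functions
\[
Y(w)=\gamma_0+\gamma_1w+\sum_i\left(\frac1{x_i-w}-\frac{x_i}{1+x_i^2}\right),\qquad \gamma_0\in\R,\quad\gamma_1\ge0,
\]
where $\{x_i\}$ is a real multiset with $\sum_i(1+x_i^2)^{-1}<\infty$. We give $\cN$ the topology of locally uniform convergence on $\C\setminus\R$. The following facts are standard.
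\begin{enumerate}[(N1)]
\item For $\Im w>0$ and $j\ge1$, we have $\sum_i|x_i-w|^{-2}\le\Im Y(w)/\Im w$ and $|Y^{(j)}(w)|\le j!\,\Im Y(w)/(\Im w)^j$.
\item The sets $\{Y\in\cN:|Y(\ii)|\le M\}$ are compact. Convergence in $\cN$ implies vague convergence of the poles, and locally uniform convergence away from the poles of the limit.
\item If $z\in\R$ is not a pole, then $|Y(\ii)-Y(z)|\le(1+z^2)Y'(z)$. This follows from $|x-z|\le|x-\ii|\,|z-\ii|$ for real $x$.
\end{enumerate}

\begin{definition}
A \emph{pole evolution} is a continuous adapted $\cN$-valued process such that
\begin{equation}\label{eq:sde}
\dd Y_t(w)=\big(Y_tY_t'+c_\beta Y_t''\big)(w)\,\dd t+\dd M_t(w),\qquad c_\beta=\frac1\beta-\frac12,
\end{equation}
for $w\in\C\setminus\R$, where the $M(w)$ are continuous local martingales with
\[
\dd\langle M(w),M(\tilde w)\rangle_t=\frac2\beta\sum_i\frac{\dd t}{(x_i(t)-w)^2(x_i(t)-\tilde w)^2}.
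\]
\end{definition}

By Cauchy's formula, It\^o's formula also applies when $w$ moves along a smooth deterministic path. In particular, $\hat Y_t(w)=Y_t(w-t^2/4)-t/2$ satisfies \eqref{eq:sde} with the additional drift $-1/2$. This is the equation of \cite{HZ}, whose main theorem gives the following (take $\mathfrak d=1/2$ there).

\begin{theorem}[{\cite[Theorem 1.15]{HZ}}]\label{thm:HZ}
Let $Y$ be a pole evolution on $\R$ with $\E\Im Y_t(\ii)$ locally bounded, so that the local martingales are martingales. Suppose that there are times $t_j\to-\infty$ and tight random variables $C_j$ such that all poles of $\hat Y_{t_j}$ are at most $C_j$, and
\begin{equation}\label{eq:airylike}
|\hat Y_{t_j}(w)-\sqrt w|\le C_j\frac{(\Im\sqrt w)^{1/2}}{\Im w}\quad\text{whenever}\quad \Im w\ge C_j\sqrt{1+\max(\Re w,0)}.
\end{equation}
Then the ordered poles of $\hat Y_t$ form the Airy$_\beta$ line ensemble.
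\end{theorem}

We replace these hypotheses by a much weaker one. For $T>0$ define
\[
Q_T(u)=T\big(u-Y_{-T}(Tu)\big),
\]
and let $\bc(T)=(c_0,c_1,c_2,c_3)$ be its first four Taylor coefficients at $u=0$. If $0$ is a pole, set $|\bc(T)|=\infty$. With $\alpha_i=-T/x_i(-T)$ we have
\begin{equation}\label{eq:Qrep}
Q_T(u)=c_0+c_1u+c_2u^2-u^3\sum_i\frac{\alpha_i^4}{1+\alpha_iu},\qquad c_2=\sum_i\alpha_i^3,\qquad c_3=-\sum_i\alpha_i^4 .
\end{equation}

\begin{theorem}\label{thm:char}
Let $Y$ be a pole evolution on $\R$. If $\bc(T)\to\be$ in probability as $T\to\infty$, then the ordered poles of $\hat Y_t$ form the Airy$_\beta$ line ensemble.
\end{theorem}

\subsection{Time inversion}

\begin{lemma}\label{lem:inv}
Let $Y$ be a pole evolution started at time $-T_0$ with $|\bc(T_0)|\le2$. For $T_*\le T\le T_0$, with probability at least $1-C_pT^{-p}$,
\[
\sup_{T\le T'\le T_0}|\bc(T')-\bc(T_0)|\le T^{-1/3}.
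\]
\end{lemma}

\begin{proof}
Stop the process when $|\bc|$ reaches $3$. Until then $|\alpha_i|\le2$ by \eqref{eq:Qrep}, so $Q_{-t}$ is holomorphic and uniformly bounded on $|u|\le1/4$. By (N2) the poles move continuously, hence so does $\bc$, and \eqref{eq:sde} extends by continuity to the real points of this disc. Write $Q=Q_{-t}$. At the point $w=|t|u$ we have
\[
u-Y_t=Q/|t|,\qquad |t|Y_t'-1=-Q'/|t|,\qquad Y_t''=-Q''/|t|^3 .
\]
It\^o's formula therefore gives
\[
\dd Q(u)=t^{-2}\big(c_\beta Q''-QQ'\big)(u)\,\dd t+\dd\tilde M_t(u),\qquad
\dd\langle\tilde M(u),\tilde M(\bar u)\rangle_t=\frac{2}{\beta t^2}\sum_i\frac{\alpha_i^4\,\dd t}{|1+\alpha_iu|^4}.
\]
On $|u|=1/8$ both rates are at most $Ct^{-2}$. By Cauchy's formula, up to time $-T$ each stopped $c_j$ has total drift at most $C/T$ and quadratic variation at most $C/T$. The exponential martingale inequality bounds the probability of a deviation larger than $T^{-1/3}$ by $C\exp(-cT^{1/3})$. Off this event the process is not stopped.
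\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}

\noindent\textit{Step 1: shifts and rates.} For $s\in\R$ let $Y^{[s]}_t(w)=Y_{t+2s}(w-s^2-ts)-s$. This is again a pole evolution, and $Y_0^{[s]}=\hat Y_{2s}$. By \eqref{eq:Qrep}, the hypothesis is equivalent to $Q_T(u)\to u^2$ in probability, locally uniformly on $\C$. With $T'=T-2s$ and $u'=(Tu+Ts-s^2)/T'$,
\[
Q_T^{[s]}(u)=T(u+s-u')+\frac T{T'}Q_{T'}(u')\longrightarrow-2su-s^2+(u+s)^2=u^2 .
\]
So each $Y^{[s]}$ satisfies the hypothesis. Apply Lemma \ref{lem:inv} conditionally on time $-T_0$ and let $T_0\to\infty$. This gives
\begin{equation}\label{eq:P}
\PP\big(|\bc^{[s]}(T)-\be|\le2T^{-1/3}\big)\ge1-C_pT^{-p},\qquad s\in\R,\quad T\ge T_* .
\end{equation}

\noindent\textit{Step 2: integrability and the top pole.} For $T=2s-t$ and $z=s^2-ts$ we have $Y^{[s]}_{-T}(w)=Y_t(w+z)-s$. On the event in \eqref{eq:P}, all $|\alpha_i|\le1$. So $Y_t$ has no pole in $(z-T,z+T)$, and $Y_t'(z)\le1$. By (N3), $\Im Y_t(\ii)\le1+z^2$ on this event. Letting $s$ vary and taking $p=5$, we see that $\E\Im Y_t(\ii)$ is locally bounded.

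For $t=0$, the intervals $(s^2-2s,s^2+2s)$ with integer $s\ge s_0$ cover $[s_0^2,\infty)$. A union bound with $p=3$ shows that, for large $R$,
\begin{equation}\label{eq:nopole}
\PP\big(Y_0\text{ has a pole in }[R/2,\infty)\big)\le C/R .
\end{equation}

\noindent\textit{Step 3: the left half-plane.} Let $\Omega_R=\{R\le|w|\le2R,\ \Re w\le0,\ \Im w\ge1\}$. We claim that for large $R$, with probability at least $1-C/R$,
\begin{equation}\label{eq:left}
|Y_0(w)-\sqrt w|\le3|w|^{1/4}/\Im w\qquad\text{for all }w\in\Omega_R .
\end{equation}
We use characteristics, as in \cite{HL}. Put $T=R^7$ and work on the event in \eqref{eq:P} with $s=0$, which is determined at time $-T$. There \eqref{eq:Qrep} gives
\[
|Q_T(u)-u^2|\le CT^{-1/3}(1+|u|^3)\qquad\text{for }|u|\le T^{1/12}/4 .
\]
Fix $w\in\Omega_R$, and let $\zeta=\sqrt w$ and $v=\Im\zeta\ge\sqrt{R/2}$. For $t\in[-T,0]$ define
\[
z_t=w-t\zeta,\qquad \eta_t=\Im z_t=\Im w+|t|v,\qquad D_t=\eta_t\big(Y_t(z_t)-\zeta\big).
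\]
We have $z_{-T}=Tu$ with $u=\zeta+w/T$. Hence
\[
|D_{-T}|=\eta_{-T}\,|w-Q_T(u)|/T\le CR^2T^{-1/3}\le1 .
\]
By \eqref{eq:sde},
\[
\dd D_t=\big(Y_t'(z_t)-v/\eta_t\big)D_t\,\dd t+c_\beta\eta_tY_t''(z_t)\,\dd t+\eta_t\,\dd M_t(z_t).
\]
Let $\rho_t=(1+|D_t|^2)^{1/2}$ and stop when $\rho_t=R^{1/4}$. Until then $\Im Y_t(z_t)\le v+|D_t|/\eta_t\le2v$. By (N1), $\Re Y_t'(z_t)-v/\eta_t\le|D_t|/\eta_t^2$. The function $(1+|D|^2)^{1/2}$ has gradient and Hessian bounded by $1$, so It\^o's formula and (N1) give
\[
\dd\rho_t\le\big(R^{1/2}\eta_t^{-2}+Cv/\eta_t\big)\dd t+\dd L_t,\qquad \dd\langle L\rangle_t\le(Cv/\eta_t)\,\dd t,
\]
for a real martingale $L$. Now $\int_{-T}^0\eta_t^{-2}\,\dd t\le1/v$ and $\int_{-T}^0(v/\eta_t)\,\dd t\le C\log R$. Therefore $\rho$ reaches $R^{1/4}$ with probability at most $\exp(-cR^{1/2}/\log R)$.

A union bound yields $|Y_0(w)-\sqrt w|\le R^{1/4}/\Im w$ on an $R^{-3}$-net of $\Omega_R$. By (N1) and Harnack's inequality, $|Y_0'|\le C\sqrt R$ within distance $R^{-3}$ of the net. This proves \eqref{eq:left}.

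\medskip
\noindent\textit{Step 4: the right half-plane.} Fix a large $R$. With probability at least $1-C/R$, there is no pole in $[R/2,\infty)$, and \eqref{eq:left} holds on every $\Omega_{2^jR}$, $j\ge0$. Work on this event and let $\Omega=\{\Re w\ge0,\ |w|\ge R\}$. For each pole $x$ and each $w\in\Omega$ we have $|x-w|\ge(|x|+|w|)/3\ge|x-\ii R|/3$. Consequently
\[
|Y_0(w)-Y_0(\ii R)|\le3|w-\ii R|\,\Im Y_0(\ii R)/R .
\]
Thus $w^{3/4}(Y_0(w)-\sqrt w)$ is holomorphic and of polynomial growth on $\Omega$. It is bounded by a deterministic constant $C(R)$ on the arc $|w|=R$, and by $3$ on the rest of the boundary. The Phragm\'en--Lindel\"of principle gives $|Y_0(w)-\sqrt w|\le C(R)|w|^{-3/4}$ on $\Omega$.

For $\Re w\ge0$ and $\Im w>0$ we have $\Im\sqrt w\ge\Im w/(2|w|^{1/2})$, hence $|w|^{-3/4}\le\sqrt2\,(\Im\sqrt w)^{1/2}/\Im w$. For $\Re w\le0$ we have $|w|^{1/4}\le2(\Im\sqrt w)^{1/2}$. So with probability at least $1-C/R$, the function $Y_0$ satisfies \eqref{eq:airylike} and the bound on the poles, with a constant depending only on $R$ and $\beta$.

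The same holds for every $Y_0^{[s]}=\hat Y_{2s}$. Theorem \ref{thm:HZ} therefore applies with $t_j=-j$. \qed

\section{Conserved quantities of the corners process}\label{sec:cons}

\subsection{Setup and statement}

Definition \ref{def:cor} commutes with affine maps, so we may assume $\xi=0$ and $\ell=1$. Put $T_k=(K-k)/g^2$. Then
\[
p_1=g,\qquad p_2=\sigma=1/T_0 .
\]
After $k$ steps we view the particles in a moving frame:
\[
x_i^k=y_i^{N-k}+k/g,\qquad G_k(h)=\sum_i\frac1{h-x_i^k}.
\]
In these terms $X_i(t)=x^k_{j(k)+i}+t^2/4$ with $k=k(t)$. The function that will converge to a pole evolution is $Y_k=g-G_k\in\cN$. The conservation law, however, is best expressed through $1/G_k$. Define
\[
Z_k=\frac{g^2}{G_k}-g,\qquad Q_k(u)=T_k\big(u-Z_k(T_ku)\big),
\]
and let $\bc_k=(c_0,c_1,c_2,c_3)$ be the first four Taylor coefficients of $Q_k$ at $0$. We call step $k$ \emph{regular} if $G_k(0)$ is finite and nonzero, and $|\bc_k|\le3$.

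When $k$ is fixed we drop it, and write $r_i=r_i(h)=(h-x_i)^{-1}$ and $B=-G'/G$. Direct expansion gives
\begin{equation}\label{eq:taylor}
\frac{G(h)^2}{G(h+v)}=G+v\sum_ir_i^2-v^2\sum_ir_i(r_i-B)^2+v^3\sum_ir_i^2(r_i-B)^2+O(v^4)
\end{equation}
as $v\to0$. In particular, $\bc_0=(0,0,1,-\kappa/\sigma^4)$.

The function $Z$ is real, rational, and preserves the upper half-plane. Its partial fraction expansion shows that if $Z$ has no pole in $|h|<d$, then
\begin{equation}\label{eq:rem}
\big|Z(h)-Z(0)-Z'(0)h-\tfrac12Z''(0)h^2\big|\le\tfrac13Z'''(0)|h|^3\qquad\text{for }|h|\le d/2 .
\end{equation}

One step of the chain is governed by $W=\sum_i\omega_ir_i$, through $G_{k+1}(h+1/g)=G(h)+W'(h)/W(h)$. Since $\sum_ir_i(r_i-B)=0$, this can be written as
\begin{equation}\label{eq:step}
G_{k+1}(h+1/g)=(G-B-U)(h),\qquad U=\frac{G'}{G}-\frac{W'}{W}=\frac{S}{G+V},
\end{equation}
where
\[
V=\sum_i(\omega_i-1)r_i,\qquad S=\sum_i(\omega_i-1)r_i(r_i-B).
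\]
The symbols $\E_k$, $\PP_k$, and $\|\cdot\|_p$ refer to the conditional law given the first $k$ steps. By Burkholder's inequality,
\begin{equation}\label{eq:khin}
\Big\|\sum_i(\omega_i-1)z_i\Big\|_p\le C_p\Big(\sum_i|z_i|^2\Big)^{1/2}\qquad\text{for all }z_i\in\C .
\end{equation}

\begin{prop}\label{prop:key}
Suppose that $|g|\ge1$ and $\kappa\le2\sigma^4$. For $T\ge T_*$, with probability at least $1-C_pT^{-p}$, the following holds for all $k\ge0$ with $T_k\ge T$: step $k$ is regular, $|\bc_k-\bc_0|\le T^{-1/3}$, and exactly $j(k)$ of the points $x_i^k$ are positive.
\end{prop}

The constants do not depend on $N$, on $\lambda$, or on the number of steps.

\subsection{One step of the chain}

In this subsection $|g|\ge1$, step $k$ is regular, and $T=T_k\ge T_*$. We set $\varrho=1/100$ and $\delta=g^{-2}$.

\begin{lemma}\label{lem:det}
We have $|r_i(0)|\le3/T$ and $|G(0)-g|\le C/T$. For $|h|\le4\varrho T$, the functions $Q,Q',Q''$ are bounded by $C$ at $h/T$, and
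\[
|G-g|\le\frac{|g|}3,\qquad |B|\le\frac CT,\qquad \sum_i|r_i|^2\le\frac CT,\qquad \sum_i|r_i|^2|r_i-B|^2\le\frac C{T^4}.
\]
\end{lemma}

\begin{proof}
We use $Z(h)=h/T-Q(h/T)/T$, $G=g^2/(g+Z)$, and $B=Z'/(g+Z)$. Regularity and \eqref{eq:taylor} give, at $h=0$,
\[
G=g+O(T^{-1}),\qquad B=\frac1{gT}+O(T^{-2}),\qquad \sum_ir_i^2\le\frac3{2T},\qquad \sum_ir_i^2(r_i-B)^2\le\frac4{T^4}.
\]
For real $r$ and $B$,
\begin{equation}\label{eq:elem}
|r|\le|B|+|r(r-B)|^{1/2}.
\end{equation}
Hence $|r_i(0)|\le3/T$.

For $|h|\le T/12$ we then have $|r_i(h)|\le2|r_i(0)|$ and $|G(h)-G(0)|\le2|h|\sum_ir_i(0)^2\le1/4$. This proves the bounds on $G$ and on $\sum|r_i|^2$, and shows that $Z$ has no pole in this disc. By \eqref{eq:rem}, $Q$ is bounded on $|u|\le1/24$. Cauchy's estimates bound its derivatives on $|u|\le4\varrho$.

It follows that $B(h)=(gT+h)^{-1}+O(T^{-2})$ for $|h|\le4\varrho T$. Finally,
\[
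r_i(h)-\frac1{gT+h}=\frac{r_i(0)-1/(gT)}{(1+hr_i(0))(1+h/(gT))}.
\]
Thus $|r_i(h)-B(h)|\le C|r_i(0)-B(0)|+CT^{-2}$, which gives the last bound.
\end{proof}

\begin{lemma}\label{lem:one}
There is an event $\cG_k$, determined by the first $k+1$ steps, with $\PP_k(\cG_k^c)\le C_p(g^2T)^{-p/2}$ and the following properties.
\begin{enumerate}[(a)]
\item On $\cG_k$, the value $G_{k+1}(0)$ is finite and nonzero. The number of positive particles is unchanged if $g>0$, and drops by one if $g<0$.
\item The vector $\Delta=(\bc_{k+1}-\bc_k)\mathbf 1_{\cG_k}$ satisfies $|\E_k\Delta|\le C\delta T^{-3/2}$ and $\|\Delta\|_p\le C_p\delta^{1/2}T^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: the noise.} By Lemma \ref{lem:det} and \eqref{eq:khin}, for $|h|\le4\varrho T$,
\[
\|V(h)\|_p\le C_pT^{-1/2},\qquad \|S(h)\|_p\le C_pT^{-2}.
\]
By Cauchy's formula the same bounds hold for the maxima over $|h|\le3\varrho T$. Let $\cG_k$ be the event that $|V|\le|g|/3$ on this smaller disc. Markov's inequality gives the bound on $\PP_k(\cG_k^c)$.

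On $\cG_k$ we have $|g|/3\le|W|\le2|g|$ on the disc. Hence $|U|\le C/T$ for $|h|\le2\varrho T$, by Cauchy's estimate for $W'$. Now write $U=S/G-SV/(GW)$. Since $\E_kS=0$, we have $|\E_kS\mathbf 1_{\cG_k}|\le\|S\|_2\,\PP_k(\cG_k^c)^{1/2}$. Therefore, for $|h|\le2\varrho T$,
\begin{equation}\label{eq:U}
|\E_kU\mathbf 1_{\cG_k}|\le C\delta T^{-5/2},\qquad \|U\mathbf 1_{\cG_k}\|_p\le C_p\delta^{1/2}T^{-2}.
\end{equation}

On $\cG_k$ the function $G-B-U$ is holomorphic and of size comparable to $|g|$ on $|h|\le2\varrho T$. Before the shift by $1/g$, the new particles are the roots of $W(h)\prod_i(h-x_i)$, and none of them lies in $[-3\varrho T,3\varrho T]$. By interlacing, the number of positive roots equals the number of positive $x_i$, or is one less. The sign of this polynomial at $0$ decides between the two cases, and $W(0)$ has the sign of $g$. This proves (a).

\medskip
\noindent\textit{Step 2: the deterministic part.} Take $|u|\le\varrho$, and put $T'=T-\delta$, $h=T'u$, and $h'=h-1/g$. Define
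\[
\tilde Z=\frac{g^2}{G-B}-g=\frac{Z+Z'/g}{1-\delta Z'}.
\]
Lemma \ref{lem:det} gives $Z''=O(T^{-3})$. Taylor's formula, together with $h'/T=u+O(1/T)$ and $h/T=u-\delta u/T$, yields
\begin{align*}
Z(h')+Z'(h')/g&=Z(h)+O(\delta T^{-3}),\\
1-\delta Z'(h')&=\frac{T'}T\Big(1+\frac{\delta Q'(u)}{T^2}+O(\delta T^{-3})\Big),\\
TZ(h)&=T'u-Q(u)+\frac{\delta uQ'(u)}T+O(\delta T^{-2}).
\end{align*}
When we combine these, the two terms of order $\delta/T$ cancel, and
\[
T'\tilde Z(h')=T'u-Q(u)+O(\delta T^{-2}).
\]

\noindent\textit{Step 3: conclusion.} By \eqref{eq:step}, on $\cG_k$ we have $Z_{k+1}(h)=\tilde Z+g^2(G-B)^{-2}U+O(|U|^2)$, where the right-hand side is evaluated at $h'$. Hence
\[
Q_{k+1}(u)-Q_k(u)=-\frac{T'g^2}{(G-B)^2}\,U+O\big(\delta T^{-2}+T|U|^2\big).
\]
The coefficient of $U$ is $O(T)$ and does not depend on the new weights. Using \eqref{eq:U} and $T|U|^2\le C|U|$, we obtain the bounds in (b) for $(Q_{k+1}-Q_k)(u)\mathbf 1_{\cG_k}$, uniformly in $|u|\le\varrho$. Cauchy's formula transfers them to the Taylor coefficients.
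\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Let $\mathcal R_l$ be the event that steps $0,\dots,l$ are regular and $\cG_0,\dots,\cG_{l-1}$ occur. For $k$ with $T_k\ge T$ put
\[
\Sigma_k=\sum_{l<k}\mathbf 1_{\mathcal R_l\cap\cG_l}(\bc_{l+1}-\bc_l).
\]
The numbers $T_l$ are spaced by $\delta\le1$. By Lemma \ref{lem:one}, the predictable part of $\Sigma$ is at most $C\sum_l\delta T_l^{-3/2}\le CT^{-1/2}$. By the inequalities of Doob and Burkholder, the maximum of its martingale part has $L^p$ norm at most $C_p(\sum_l\delta T_l^{-2})^{1/2}\le C_pT^{-1/2}$. Thus
\[
\PP\big(\max_k|\Sigma_k|>T^{-1/3}\big)\le C_pT^{-p/6}.
\]
Moreover $g^2T_l=K-l\ge T$, so for $p\ge4$
\[
\sum_l\PP(\mathcal R_l\cap\cG_l^c)\le C_p\sum_l(K-l)^{-p/2}\le C_pT^{1-p/2}.
\]
Outside these events we use $|\bc_0|\le2$ and induction on $k$. They show that $\mathcal R_k$ holds and $\bc_k-\bc_0=\Sigma_k$ for all $k$ with $T_k\ge T$. The count of positive particles follows from Lemma \ref{lem:one}(a). Since $p$ is arbitrary, the proof is complete. \qed

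\section{Random process convergence}\label{sec:conv}

In Sections \ref{ssec:tight} and \ref{ssec:id} we prove Theorem \ref{thm:all} for the corners process. We assume \eqref{eq:eps} and keep the normalization of Section \ref{sec:cons}.

\subsection{Moving the critical point}\label{ssec:tight}

Proposition \ref{prop:key} controls the times $t\le-T_*$. To reach later times we apply it to other points $\xi^s=T_0s$. A superscript $s$ marks the parameters attached to $\xi^s$. In our frame, the origin of the frame attached to $\xi^s$ is located at step $k$ at the point $z_k^s=\xi^s-k/p_1^s+k/g$.

\begin{lemma}\label{lem:shift}
We have $|g|\to\infty$ and $T_0\to\infty$. For each fixed $s$, eventually $m^s=m$, and
\[
\eps^s\to0,\qquad \ell^s\to1,\qquad p_1^s=g-s+o(1),\qquad K^s=K+(2s+o(1))g^2 .
\]
Moreover, $z^s_{k(t)}\to s^2-ts$ uniformly on compact sets of $t$.
\end{lemma}

\begin{proof}
By definition $|g|\ge1/\eps$. The Cauchy--Schwarz inequality gives $\sigma^3=\sum_ia_i^2(a_i-b)\le(p_2\kappa)^{1/2}$, so $T_0=p_2/\sigma^2\ge\eps^{-4}$. By \eqref{eq:elem}, $|a_i|\le2\eps\sigma$.

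For $|u|\le1/(4\eps)$ we therefore have $|T_0ua_i|\le1/2$ and $|G_0(T_0u)-g|\le2|u|\le|g|/2$. This shows that $m^s=m$, and that $Q_0$ has no pole in this disc. By \eqref{eq:rem}, $Q_0(u)\to u^2$ locally uniformly on $\C$.

It follows that $Z_0(\xi^s)=s-Q_0(s)/T_0\to s$, and hence $p_1^s=g^2/(g+Z_0(\xi^s))=g-s+o(1)$. Put $\chi=(p_1^s/g)^2$, which tends to $1$. Applying \eqref{eq:taylor} at $\xi^s$, we get
\[
p_2^s=\frac\chi{T_0}\Big(1-\frac{Q_0'(s)}{T_0}\Big),\qquad (\sigma^s)^3=\frac{\chi\,Q_0''(s)}{2T_0^3},\qquad \kappa^s=-\frac{\chi\,Q_0'''(s)}{6T_0^4}.
\]
These formulas give $\ell^s\to1$, $\eps^s\to0$, and
\[
K^s=\frac{g^2T_0}{1-Q_0'(s)/T_0}=K+(2s+o(1))g^2 .
\]
Finally, $z_k^s=T_0s-(T_0-T_k)Z_0(\xi^s)=Q_0(s)+T_kZ_0(\xi^s)$, and $T_{k(t)}\to-t$.
\end{proof}

\begin{lemma}\label{lem:tight}
Fix $H>0$. The variables $\sup_{|t|\le H}|Y_{k(t)}(\ii)|$ and $\sup_{|t|\le H}\max(X_1(t),0)$ are tight, and $\inf_{|t|\le H}X_0(t)\to+\infty$ in probability.
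\end{lemma}

\begin{proof}
Take $s\ge\max(T_*,H+1)$. By Lemma \ref{lem:shift}, for $|t|\le H$ we eventually have $k(t)\ge0$ and $T^s_{k(t)}=2s-t+o(1)\ge s$. Since $K^s\le N$, all these levels exist.

Apply Proposition \ref{prop:key} to $\xi^s$ with $T=s$, and then Lemma \ref{lem:det}. With probability at least $1-C/s$, for all $k=k(t)$ with $|t|\le H$,
\[
x^k_{j(k)+1}<z_k^s<x^k_{j(k)},\qquad |Y_k(z_k^s)|\le s+C,\qquad Y_k'(z_k^s)\le C .
\]
By (N3), $|Y_k(\ii)|$ is then bounded by a constant depending only on $s$, $H$, and $\beta$. Since $z_k^s=s^2-ts+o(1)$ and $s$ can be arbitrarily large, all three claims follow.
\end{proof}

\subsection{Identification of the limit}\label{ssec:id}

\noindent\textit{Step 1: the limiting equation.} Suppose that $|Y_k(\ii)|\le M$, and let $w,\tilde w$ range over a compact subset of $\C\setminus\R$. In this step the constants may depend on $M$ and on the compact set.

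By (N1) and (N2), the function $Y=Y_k$, its derivatives, and $\sum_i|r_i|^2$ are bounded. Also $G=g+O(1)$ and $B=Y'/g+YY'/g^2+O(|g|^{-3})$. Hence \eqref{eq:step} gives
\[
Y_{k+1}(w)-Y_k(w)=g^{-2}\big(YY'-\tfrac12Y''\big)(w)+U(w-1/g)+O(|g|^{-3}).
\]
We have $|W'|\le|\Im W|/|\Im w|$, and likewise for $G$, so $|U|\le2/|\Im w|$. By \eqref{eq:khin}, all moments of $S$ and $V$ are bounded. Iterating the identity $U=S/G-UV/G$, we obtain
\[
U=\frac SG-\frac{SV}{G^2}+\frac{SV^2}{G^3}-\frac{UV^3}{G^3}.
\]
Recall that $\omega_i$ has variance $2/\beta$, and that $Y''=-2\sum_ir_i^3$. It follows that $\E_k|U|^4=O(g^{-4})$, and
\[
\E_kU(w)=\frac{Y''(w)}{\beta g^2}+O(|g|^{-3}),\qquad
\E_kU(w)U(\tilde w)=\frac2{\beta g^2}\sum_ir_i(w)^2r_i(\tilde w)^2+O(|g|^{-3}).
\]

One step of the chain lasts $g^{-2}$ in the time $t$. Stop the process when $|Y_k(\ii)|$ exceeds $M$. By Burkholder's inequality and Kolmogorov's criterion, its linear interpolation is tight for each $w$. Lemma \ref{lem:tight} and (N2) then show that $t\mapsto Y_{k(t)}$ is tight as an $\cN$-valued process on $\R$, with continuous limit points.

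The drift and the covariance computed above converge to those in \eqref{eq:sde}, uniformly on the compact sets of (N2), and the latter are continuous functions on $\cN$. By the standard martingale problem argument \cite[Chapters 4 and 7]{EK}, every subsequential limit $(Y_t)_{t\in\R}$ is a pole evolution.

\medskip
\noindent\textit{Step 2: the condition at $-\infty$.} Fix $T\ge T_*$ and let $k=k(-T)$. By Proposition \ref{prop:key}, with probability at least $1-C/T$, step $k$ is regular and $|\bc_k-\be|\le T^{-1/3}+\eps^4$. On this event Lemma \ref{lem:det} shows that there is no particle in $(-T/3,T/3)$, and that
\[
Y_k=\frac{Z_k}{1+Z_k/g}=Z_k+O(1/|g|)\qquad\text{for }|h|\le4\varrho T .
\]
Since $T_k\to T$, Cauchy's estimates and (N2) show that the limit satisfies $\PP(|\bc(T)-\be|\le2T^{-1/3})\ge1-C/T$. By Theorem \ref{thm:char}, the poles of $Y_t$ have the law of $\AB_i(t)-t^2/4$.

\medskip
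\noindent\textit{Step 3: the particles.} By Skorokhod's theorem we may assume that the convergence is almost sure along a subsequence, jointly with the variables in Lemma \ref{lem:tight} for all integers $H$. Let $t'\to t$ along this subsequence. By (N2), the particles at step $k(t')$ converge vaguely to the poles of $Y_t$. Those with labels $i\le0$ in \eqref{eq:Xcor} escape to $+\infty$, and those with labels $i\ge1$ stay bounded above. The limit has infinitely many poles, so $X_i(t')\to\AB_i(t)$ for each $i\ge1$. As the limiting curves are continuous, this is locally uniform convergence.

This proves Theorem \ref{thm:all} for the corners process, and with it (i)$\Rightarrow$(ii) in Theorem \ref{thm:cor}. \qed

\subsection{Necessity}\label{ssec:nec}

The implication (ii)$\Rightarrow$(iii) holds because each $\AB_1(t)$ has the Tracy--Widom$_\beta$ law. Now assume (iii), and suppose that $\Lambda\le L^3$ along a subsequence, to which we pass.

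First, $g\to\infty$. Otherwise, along a further subsequence, there would be fixed $0\le t<t'$ with $k(t)=k(t')$. Then $X_1(t')-X_1(t)=(t'^2-t^2)/4$, so the two variables could not have the same limit law. Next, $T_0\to\infty$, because $X_1(t)=-\infty$ for $t<-T_0$.

Since $a_1(a_1-b)^2\le\sigma^3$, we have $a_1\le b+\sigma$. Once $g\ge1$, this gives $\kappa\le a_1\sigma^3\le2\sigma^4$, so Proposition \ref{prop:key} applies. On the other hand, \eqref{eq:elem} gives
\[
\kappa^{1/4}/\sigma\ge a_1/\sigma-b/\sigma\ge1/L-1/g .
\]
Hence eventually $\kappa/\sigma^4\ge\nu:=(2L)^{-4}$.

Fix $T$ large in terms of $\nu$, and let $k=k(-T)$. With probability at least $1-C/T$, all $x_i^k$ are negative, and $\bc_k$ satisfies $c_2\le2$ and $-c_3\ge\nu/2$. At $h=0$ we then have $0<r_i\le r_1$, so
\[
\sum_ir_i^2(r_i-B)^2\le r_1\sum_ir_i(r_i-B)^2 .
\]
By \eqref{eq:taylor} this reads $-c_3\le T_kr_1c_2$. Therefore $|x_1^k|=1/r_1\le4T_k/\nu$, and eventually
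\[
\PP\big(X_1(-T)\ge T^2/4-4(T+1)/\nu\big)\ge1-C/T .
\]
For large $T$ this is incompatible with the convergence of $X_1(-T)$ to a law on $\R$ that does not depend on $T$. Theorem \ref{thm:cor} is proved. \qed

\subsection{Dyson Brownian Motion: proof of Theorems \ref{thm:dbm} and \ref{thm:all}}

By translation and diffusive scaling we may again assume $\xi=0$ and $\ell=1$. Put $g=p_1$ and $T_0=\tau=1/\sigma$. For $t\ge-T_0$ let
\[
x_i(t)=\lambda_i(T_0+t)-g(T_0+t),\qquad Y_t(w)=g-\sum_i\frac1{w-x_i(t)},
\]
so that $X_i(t)=x_{m+i}(t)+t^2/4$. Apply It\^o's formula and symmetrize the interaction, which removes its singularity. This shows that $Y$ is exactly a pole evolution, with $\bc(T_0)=(0,0,1,-\kappa/\sigma^4)$.

Lemma \ref{lem:inv} now takes the place of Proposition \ref{prop:key}, and \eqref{eq:Qrep} takes the place of Lemma \ref{lem:det}. As long as $\bc$ is finite no particle touches the origin, so exactly $m$ particles remain positive.

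Assume \eqref{eq:eps}. As before $T_0\ge\eps^{-4}$, and $Q_{T_0}(u)\to u^2$ by \eqref{eq:Qrep}. The computation in Lemma \ref{lem:shift} holds with $Z_0=Y_{-T_0}$, $p_1^s=g-Z_0(\xi^s)$, and $\chi=1$. It gives $\eps^s\to0$, $\ell^s\to1$, and $\tau^s=T_0+2s+o(1)$. The origin of the new frame is at
\[
T_0s-(T_0+t)Z_0(\xi^s)=s^2-ts+o(1).
\]
Lemma \ref{lem:tight} follows with the same proof. The three steps of Section \ref{ssec:id} also apply, and in Step 1 the drift and the covariance are now exact. This proves Theorem \ref{thm:all} for the DBM.

For necessity, assume (iii) and $\Lambda\le L^3$. Again $T_0\to\infty$, and now $L^{-4}\le\kappa/\sigma^4\le1$. With probability at least $1-C/T$, all particles are negative at time $-T$, with $c_2\le2$ and $-c_3\ge L^{-4}/2$. By \eqref{eq:Qrep}, $-c_3\le\alpha_1c_2$, so $X_1(-T)\ge T^2/4-4L^4T$. This is the same contradiction as in Section \ref{ssec:nec}, and Theorem \ref{thm:dbm} follows. \qed

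\end{document}
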